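\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\proj}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\seq}{\subseteq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Every Curve over $\overline{\F}_p$ has a Singular Model on a K3 Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which curves are birational to a curve on a K3 surface. Let $p$ be an
odd prime and fix a K3 surface $X$ over $\overline{\F}_p$ with a non-isotrivial
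genus one fibration. We prove that every curve over $\overline{\F}_p$, of every
genus, is birational to infinitely many curves on $X$. We deduce that every
smooth curve of genus at least two over $\overline{\F}_p$ is the reduction of a
curve with a singular model on a K3 surface in characteristic zero. In the
opposite direction, we find in every large genus a complex curve, defined over a
field of transcendence degree $24$, which has no singular model on any K3
surface.
\end{abstract}

\section{Introduction}

Let $C$ be an integral projective curve over an algebraically closed field. By a
\emph{singular model} of $C$ on a surface $X$ we mean a morphism $f:C\to X$ which
is birational onto its image. No condition is put on the singularities of
$f(C)$, and all K3 surfaces are projective. This article is about the following
question, with which Kemeny opens \cite{kemeny}.

\begin{quest}
Which curves have a singular model on a K3 surface?
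\end{quest}

Over $\C$, the curves of genus $h\geq 2$ with such a model lie in a countable
union of subvarieties of $\mathcal{M}_h$, each of dimension at most $h+19$. So a
very general curve of genus $h\geq 12$ has no model, whereas a general curve of
genus $h\leq 11$ has one, \cite{mori-mukai}, \cite{fkps}. Let
$$\eta:\mathcal{T}^n_{g,k}\to\mathcal{M}_h,\qquad h=k^2(g-1)+1-n,$$
be the forgetful map on the stack of unramified models in $|kL|$, where $(X,L)$
is primitively polarized of genus $g$. For $h$ large the bound $h+19$ is attained
by images of these maps, \cite{kemeny}, \cite{cfgk}. On a fixed complex K3
surface the corresponding bound is $h$, and it is attained as well,
\cite{chen-gounelas}.

Much less is known about individual curves. A smooth curve on a K3 surface has
nonsurjective Wahl map, \cite{wahl}, and there is a converse, \cite{abs}. This
obstruction can already disappear for the normalization of a curve with one
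node, \cite{sernesi}. The marked Wahl map of \cite{kemeny} replaces it when the
nodes are few and their preimages are given.

\subsection{Curves over the algebraic closure of a finite field}

Throughout, $p$ is an odd prime and $\F:=\overline{\F}_p$. We call a genus one
fibration \emph{non-isotrivial} if its generic fibre is smooth and has
nonconstant $j$-invariant. It need not have a section. Our main result answers
the Question over $\F$: all curves have a model, and a single K3 surface serves
for all of them.

\begin{thm}\label{main}
Let $X$ be a K3 surface over $\F$ with a non-isotrivial genus one fibration. Then
every integral projective curve over $\F$ has singular models on $X$, of
arbitrarily large degree.
\end{thm}

For a unirational K3 surface such a statement would be no surprise. The theorem
applies, however, to ordinary K3 surfaces, for instance to the Kummer surface of
a product of two ordinary elliptic curves. On these, curves of genus $h$ move in
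families of dimension at most $h$, just as over $\C$ (Lemma \ref{dim-bound}).
Theorem \ref{main} says that countably many such families pass through all the
$\F$-points of the $(3h-3)$-dimensional space $\mathcal{M}_h$.

A complex threefold into which every smooth curve embeds is rationally connected,
\cite{lou}. Taking $X$ ordinary below, we see that this fails over $\F$.

\begin{cor}\label{threefold}
Let $X$ be as in Theorem \ref{main}. Every smooth, connected, projective curve
over $\F$ admits a closed embedding into $X\times\proj^1$.
\end{cor}

The closest earlier result is the theorem of Bogomolov and Tschinkel that every
$\F$-point of a Kummer surface lies on a rational curve, \cite{bt}. It concerns
the points of the surface rather than the moduli of the curve, and our method is
different. We pull the fibration back along a one-parameter family of covers
$C\to\proj^1$, keeping $C$ fixed, and look for a member on which a new section
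appears. When a branch point crosses a multiplicative fibre, the monodromy on the
essential part of the cohomology is a reflection. A Frobenius element congruent
to this reflection modulo $\ell$ has $-1$ as a simple eigenvalue. The constant
quadratic twist then has analytic rank one, and the Gross--Zagier theorem over
function fields supplies the section.

The arithmetic ingredients are due to others. The monodromy of such families of
pullbacks was studied by Katz, \cite[Ch.\ 7]{katz}, and Ulmer used monodromy to
produce $L$-functions with small order of vanishing, \cite{ulmer-nv}. The use of
a Frobenius of determinant $-1$ to force algebraic classes is familiar from the
study of Picard numbers of K3 surfaces, see \cite{cej}. The deep input is the
Birch--Swinnerton-Dyer conjecture in analytic rank one over function fields,
announced for $p>3$ by Ulmer, \cite{ulmer-analogies}, and proved in general by
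Qiu, \cite{qiu}.

\subsection{Lifting to characteristic zero}

Singular models on ordinary K3 surfaces lift to characteristic zero. In Section
\ref{lifting} we use this to show:

\begin{thm}\label{lift}
Let $C$ be a smooth curve of genus $h\geq 2$ over $\F$. There is a finite
extension $\Lambda$ of the Witt ring $W(\F)$ and a smooth projective curve over
$\Lambda$ whose special fibre is $C$ and whose geometric generic fibre has a
singular model on a K3 surface.
\end{thm}

Thus no property of the reduction modulo an odd prime can prevent a curve with
good reduction from having a singular model on a K3 surface.

\subsection{An obstruction for a family of curves}

Over $\C$ there is nevertheless a necessary condition which is independent of the
degree of the surface and of the class and singularities of the model. It is a
condition on families. For a subspace $U\seq H^1(C,T_C)$, define
\begin{align*}
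\Phi_U:\Hom(U,H^0(C,K_C))&\to\Hom(\textstyle\bigwedge^2U,H^1(C,\OO_C)),\\
\Phi_U(\sigma)(v\wedge w)&=v\cup\sigma(w)-w\cup\sigma(v).
\end{align*}
The following is a form of the cubic condition of Donagi and Markman,
\cite{donagi-markman}.

\begin{prop}\label{obstruction}
Let $\mathcal{C}\to S$ be a family of smooth curves of genus $h\geq 2$ over a
smooth complex variety, with injective Kodaira--Spencer maps. Assume that the
very general fibre has a singular model on a K3 surface. Then for general
$s\in S$ there is a subspace $U\seq T_sS\seq H^1(C_s,T_{C_s})$, with
$\dim U\geq\dim S-19$, such that the kernel of $\Phi_U$ contains an injective
map.
\end{prop}

Counting moduli gives curves without a model only over fields of transcendence
degree $h+20$. With Proposition \ref{obstruction} we obtain a bound which does
not depend on the genus.

\begin{thm}\label{trdeg}
For every $h\geq 189$ there is a smooth complex curve of genus $h$, defined over
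a field of transcendence degree $24$ over $\Q$, which has no singular model on
any K3 surface.
\end{thm}

We do not know whether every curve over $\overline{\Q}$ has a singular model on a
K3 surface. We also leave open whether Theorem \ref{main} holds for $p=2$, or for
all K3 surfaces over $\F$, and we make no claim that our models are nodal or
unramified.

\section{New sections on elliptic surfaces}\label{sections}

In this section we show that any curve over $\F$ can be made a cover of $\proj^1$
in such a way that a given elliptic surface acquires a new section. The result we
need later is Proposition \ref{new-section}. Fix an odd prime $\ell\neq p$.

Let $C$ be a smooth, projective, geometrically connected curve over $\F_q$. Let
$E$ be an elliptic curve over $\F_q(C)$ with nonconstant $j$-invariant, and let
$Y\to C$ be its minimal regular model. Consider the classes in
$H^2(Y_{\F},\Q_\ell(1))$ of the zero section, of a fibre, and of the fibre
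components which miss the zero section. They form a basis of a nondegenerate
subspace $T(Y)$, \cite{shioda}. We write $V(Y):=T(Y)^\perp$. The geometric
Frobenius $\Fr$ acts on $V(Y)$ by an isometry, and the $L$-function of $E$ is
$$L(E,t)=\det(1-qt\Fr\mid V(Y)),$$
see \cite[Lecture 3]{ulmer-pcmi}. We will use the following theorem,
\cite[\S 1.2]{qiu}.

\begin{thm}[Qiu]\label{gz}
If $L(E,t)$ has a simple zero at $t=q^{-1}$, then $E(\F_q(C))$ has rank one.
\end{thm}

\begin{lem}\label{congruence}
Set $N=\dim V(Y)$, and assume that the characteristic polynomial of $\Fr$ on
$V(Y)$ is congruent to $(x+1)(x-1)^{N-1}$ modulo $\ell$. Then there is a point
$P\in E(\F_{q^2}(C))$ of infinite order whose conjugate over $\F_q(C)$ is $-P$.
\end{lem}

\begin{proof}
The determinant of an isometry is $\pm1$. As $\ell$ is odd, the congruence gives
$\det\Fr=-1$. Since $\Fr^{-1}$ is the adjoint of $\Fr$,
$$\det(1+\Fr)=\det(\Fr)\det(1+\Fr^{-1})=-\det(1+\Fr).$$
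So $-1$ is a root of the characteristic polynomial. It is a simple root, because
it is simple modulo $\ell$.

Let $E'$ be the twist of $E$ by the quadratic extension $\F_{q^2}(C)/\F_q(C)$.
Then $L(E',t)=L(E,-t)$ has a simple zero at $t=q^{-1}$. By Theorem \ref{gz},
$E'(\F_q(C))$ contains a point of infinite order. This group consists of the
points of $E(\F_{q^2}(C))$ on which conjugation acts as $-1$.
\end{proof}

Now let $\pi:Y\to\proj^1$ be a smooth, relatively minimal, non-isotrivial
elliptic surface over $\F$, with zero section $O$. Let $r$ be a coordinate on
$\proj^1$ and let $E/\F(r)$ be the generic fibre. We assume that the fibre over
$\infty$ is smooth and that the fibre over $0$ has type $I_m$ for some $m\geq 1$.
Let $\Sigma\seq\F$ be the set of points with singular fibre.

Let $C$ be a smooth, connected, projective curve over $\F$. We call a morphism
$u:C\to\proj^1$ of degree $d\geq 3$ \emph{adapted} if:
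\begin{itemize}
\item $u^*(0)=2c+c_3+\dots+c_d$, for distinct points $c,c_3,\dots,c_d$;
\item $u$ is \'etale over $\Sigma\setminus\{0\}$.
\end{itemize}
An adapted morphism is separable, as it has a simple zero. For $s\in\mathbb{A}^1$
put $u_s:=u+s$, and let $Y_s\to C$ be the pullback of $Y$ along $u_s$. The $Y_s$
are the fibres of a flat projective morphism $\mathcal{Y}\to\mathbb{A}^1$.

The surface $Y_s$ is smooth at $(x,y)\in C\times Y$ whenever $u_s$ is \'etale at
$x$ or $\pi$ is smooth at $y$. Let $S\seq\mathbb{A}^1$ be the dense open set of
those $s$ for which $u_s$ is \'etale over $\Sigma$. For $s\in S$ the surface
$Y_s$ is smooth and relatively minimal over $C$. The spaces $V(Y_s)$ form a lisse
$\Q_\ell$-sheaf $\mathcal{V}$ on $S$.

\begin{lem}\label{reflection}
If $u$ is adapted, then the geometric monodromy group of $\mathcal{V}$ contains a
reflection.
\end{lem}

\begin{proof}
We compute the local monodromy at $s=0$. The only singular points of $Y_0$ are
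the $m$ nodes of its fibre over $c$. Near a node of the $I_m$ fibre of $Y$ there
are formal coordinates $x,y$ with $r=xy$. As $p$ is odd, there is a formal
coordinate $z$ at $c$ with $u=z^2$. So near each of these $m$ points,
$\mathcal{Y}$ has the equation
$$xy=z^2+s.$$
Let $\tau$ be an element of the inertia group at $0$ which changes the sign of
$\sqrt{s}$. By the Picard--Lefschetz formula, \cite[Thm.\ 3.4]{sga7}, $\tau$ acts
on $H^2(\Q_\ell(1))$ of the geometric generic fibre as the product of the
reflections in $m$ pairwise orthogonal vanishing classes of square $-2$. This is
an involution whose $(-1)$-eigenspace has dimension $m$.

Next consider the action on $T$. The classes of the zero section and of a fibre
are fixed. The other basis vectors are indexed by pairs, consisting of a point of
$C$ at which $u+s$ takes a value in $\Sigma$ and a non-identity component of the
fibre of $Y$ over that value. Inertia acts only on the first entry. By Hensel's
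lemma all these points are defined over $\F[[s]]$, except for the two points
$z=\pm\sqrt{-s}$, which $\tau$ interchanges. The fibre $I_m$ has $m-1$
non-identity components, so the $(-1)$-eigenspace of $\tau$ on $T$ has dimension
$m-1$. Its $(-1)$-eigenspace on $T^\perp$ therefore has dimension one.
\end{proof}

\begin{prop}\label{new-section}
Let $u:C\to\proj^1$ be adapted. For infinitely many $s\in S(\F)$, the surface
$Y_s\to C$ has a section $P$ such that no nonzero multiple of $P$ is the pullback
of a section of $Y\to\proj^1$.
\end{prop}

\begin{proof}
The group $E(\F(r))$ is finitely generated, because $E$ is not constant. Choose a
finite field $\F_{q_0}$ over which $Y$, $C$, $u$ and all elements of $E(\F(r))$
are defined. Then $S$ and $\mathcal{V}$ are defined over $\F_{q_0}$.

The arithmetic fundamental group of $S$ preserves a $\Z_\ell$-lattice in a stalk
of $\mathcal{V}$. Let $G$ be its image in the automorphism group of this lattice
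modulo $\ell$. After enlarging $q_0$, the geometric fundamental group also
surjects onto $G$. By Lemma \ref{reflection}, $G$ contains an element $\bar\tau$
with characteristic polynomial $(x+1)(x-1)^{N-1}$, where $N$ is the rank of
$\mathcal{V}$. By the Chebotarev density theorem for curves over finite fields,
the number of $s\in S(\F_q)$ whose Frobenius is conjugate to $\bar\tau$ tends to
infinity as $q$ runs through the powers of $q_0$.

For such an $s$, Lemma \ref{congruence} gives a section $P$ of $Y_s$ of infinite
order on which the Frobenius of $\F/\F_q$ acts as $-1$. The pullback of any
section of $Y$ is defined over $\F_q$. So if $nP$ is such a pullback, then
$nP=-nP$, and hence $n=0$.
\end{proof}

\section{Construction of the singular models}\label{models}

We will deduce Theorem \ref{main} from the following more general statement.

\begin{thm}\label{general}
Let $\pi:Y\to\proj^1$ be a non-isotrivial elliptic surface over $\F$ with zero
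section $O$. Let $\varphi:Y\dashrightarrow X$ be a dominant rational map to an
integral projective surface, and assume that the differential of
$\varphi\circ O:\proj^1\to X$ is not identically zero. Then every integral
projective curve over $\F$ has singular models on $X$, of arbitrarily large
degree.
\end{thm}

We begin with some reductions. The $j$-invariant has a pole. The fibre there is
multiplicative, or becomes so after a ramified quadratic base change. Pulling
back along a double cover $\proj^1\to\proj^1$ if necessary, and passing to the
minimal regular model, we may assume that $Y$ has a fibre of type $I_m$,
$m\geq 1$. The hypothesis on $\varphi\circ O$ is preserved, as $p$ is odd. Choose
the coordinate $r$ so that this fibre lies over $0$, and so that:
\begin{itemize}
\item the fibre over $\infty$ is smooth;
\item $\varphi$ is defined at $O(\infty)$;
\item the differential of $\varphi\circ O$ is nonzero at $\infty$.
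\end{itemize}
We are now in the situation of Section \ref{sections}.

Choose dense open sets $Y^\circ\seq Y$ and $X^\circ\seq X$ such that
$\varphi:Y^\circ\to X^\circ$ is finite and flat, of degree $e$ say. Let
$Z_1,\dots,Z_a\seq Y\times Y$ be the closures of the irreducible components of
$Y^\circ\times_{X^\circ}Y^\circ$ other than the diagonal, with their reduced
structures. Each is a surface dominating both factors. So
$$B_j:=(\pi\times\pi)(Z_j)\seq\proj^1\times\proj^1$$
is either all of $\proj^1\times\proj^1$ or a curve dominating both factors. Let
$\Theta\seq\F$ be the finite set of those $\theta$ for which some $B_j$ is the
graph of $r\mapsto r+\theta$.

Let $C_0$ be an integral projective curve, let $C$ be its normalization, of genus
$h$, and let $D_0\seq C$ be the conductor subscheme.

\begin{lem}\label{choose-u}
There is an adapted morphism $u:C\to\proj^1$ with the following properties.
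\begin{enumerate}
\item Its degree $d$ is a prime. It exceeds $e+1$, and it exceeds the degree of
the first projection of every $B_j$ which is a curve.
\item Its polar divisor $D$ contains $D_0$ and has a point $x_0$ of multiplicity
one.
\item No nonzero element of $\Theta$ is a branch point of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a prime $d\geq 2h+3$ as in (1) with $d>\deg D_0$, an effective divisor $D$
of degree $d$ as in (2), and a point $c$ outside $D$. The divisor $D-2c$ is very
ample. So it is linearly equivalent to a reduced divisor $c_3+\dots+c_d$ which
avoids $c$ and $D$. Let $u$ be a function with divisor $2c+c_3+\dots+c_d-D$. It
is separable, so it has finitely many branch points. Multiplying $u$ by a general
constant moves those different from $0$ and $\infty$ off the finite set
$\Sigma\cup\Theta$.
\end{proof}

Fix such a $u$. The next lemma will be used to show that $\varphi$ is generically
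injective on the curves we construct.

\begin{lem}\label{correspondence}
The following holds for all but finitely many $s\in\F$. Let
$\Gamma\seq C\times C$ be an integral curve, different from the diagonal, such
that $(u_s\times u_s)(\Gamma)$ is one of the $B_j$. Then the second projection
$\Gamma\to C$ has degree greater than $e$.
\end{lem}

\begin{proof}
We treat each curve $B_j$ separately. The monodromy group of $u$ is transitive of
prime degree and contains a transposition, coming from the fibre over $0$. So it
is the full symmetric group. If $B_j$ is the diagonal, then $\Gamma$ is the
unique non-diagonal component of $C\times_{\proj^1}C$. It has degree $d-1>e$ over
$C$.

Suppose $B_j$ is not the diagonal. Let $B$ be its normalization, with projections
$r_1,r_2:B\to\proj^1$. The function $r_2-r_1$ is either nonconstant or a nonzero
element of $\Theta$. By Lemma \ref{choose-u}(3), in both cases its value is a
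branch point of $u$ at only finitely many points of $B$. Furthermore, at all but
finitely many points the ramification index of $r_1$ equals its inseparable
degree, which is odd. Hence, for all but finitely many $s$, there is a point
$b\in B$ such that $r_1(b)=s$, the ramification index of $r_1$ at $b$ is odd, and
$r_2(b)$ is not a branch point of $u_s$.

For $i=1,2$, let $\Omega_i$ be the geometric generic fibre of the pullback of
$u_s$ along $r_i$. It is a set of $d$ elements, with an action of the absolute
Galois group $G$ of $\F(B)$. The action on $\Omega_1$ is transitive, since $d$ is
a prime greater than $\deg r_1$. The inertia group at $b$ acts on $\Omega_1$
through a transposition and acts trivially on $\Omega_2$. So the kernel $G'$ of
the action on $\Omega_2$ acts nontrivially on $\Omega_1$. As $G'$ is normal in
$G$, its orbits on $\Omega_1$ all have the same size. Since $d$ is prime, $G'$ is
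transitive on $\Omega_1$.

The curve $\Gamma$ corresponds to a $G$-orbit in $\Omega_1\times\Omega_2$. This
orbit contains $\Omega_1\times\{\omega\}$ for some $\omega\in\Omega_2$. Thus the
second projection of $\Gamma$ has degree at least $d>e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose $s$ satisfying both Proposition \ref{new-section} and Lemma
\ref{correspondence}, and let $P$ be the resulting section of $Y_s$. For
$n\geq 1$, let $\gamma_n:C\to Y$ be the composition of $nP$ with $Y_s\to Y$. Then
$\pi\circ\gamma_n=u_s$.

First, $\gamma_n$ is birational onto its image. Indeed, the function field of
$\gamma_n(C)$ lies between $\F(u_s)$ and $\F(C)$, an extension of prime degree.
If it were $\F(u_s)$, then $nP$ would be the pullback of a section of $Y$.

Next, let $H$ be an ample divisor on $Y$. The section $P$ has infinite order, so
its canonical height is positive. By the height formula, \cite{shioda}, the
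intersection number $(nP\cdot O)$ on $Y_s$ tends to infinity with $n$. This
number equals $(\gamma_n(C)\cdot O)$ on $Y$, and a multiple of $H$ minus $O$ is
ample. Hence
\begin{equation}\label{growth}
(H\cdot\gamma_n(C))\to\infty.
\end{equation}
In particular $\gamma_n(C)$ meets $Y^\circ$ for large $n$, and
$\varphi\circ\gamma_n$ extends to a nonconstant morphism $f_n:C\to X$.

The fibres of $Y_s$ over the points of $D$ are smooth. Thus $P$ restricts to a
section of an elliptic curve over the Artinian scheme $2D$. This section is
defined over a finite field, so it has finite order. From now on we take $n$
divisible by this order. Then $\gamma_n$ agrees with $O\circ u_s$ on $2D$, which
has two consequences.
\begin{itemize}
\item The morphism $f_n$ maps the scheme $D$, and hence $D_0$, to the reduced
point $\varphi(O(\infty))$. Constants and elements of the conductor ideal are
regular functions on $C_0$. So $f_n$ factors through $C_0$.
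\item The differential of $f_n$ at $x_0$ is that of $\varphi\circ O\circ u_s$,
which is nonzero. So $f_n$ is separable onto its image.
\end{itemize}

We claim that $f_n$ is birational onto its image for $n$ large. Suppose it is
not, and let $C'$ be the normalization of $f_n(C)$. The morphism $C\to C'$ is
separable. Its degree is at most $e$, because $\gamma_n$ is generically
injective. Let $\Gamma$ be a non-diagonal component of $C\times_{C'}C$. Both
projections $\Gamma\to C$ have degree at most $e$. For general $(x,y)\in\Gamma$,
the points $\gamma_n(x)$ and $\gamma_n(y)$ are distinct, lie in $Y^\circ$, and
have the same image in $X^\circ$. So
$$(\gamma_n\times\gamma_n)(\Gamma)\seq Z_j$$
for some $j$. By Lemma \ref{correspondence}, $B_j$ is not a curve.

Thus $Z_j\to\proj^1\times\proj^1$ is generically finite, and the pullback $N_j$
of $\OO(1,1)$ to $Z_j$ is big. Fix an integer $b_j>0$ and a nonzero section of
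$N_j^{b_j}\otimes\mathrm{pr}_1^*\OO_Y(-H)$, with zero locus $A_j\seq Z_j$. These
do not depend on $n$. If $(\gamma_n\times\gamma_n)(\Gamma)\seq A_j$, then
$\gamma_n(C)$ is one of the finitely many curves in $\mathrm{pr}_1(A_j)$.
Otherwise the section pulls back to a nonzero section on the normalization of
$\Gamma$. The pullback of $N_j$ has degree at most $2ed$ there, so
$$(H\cdot\gamma_n(C))\leq 2edb_j.$$
For large $n$, both alternatives contradict (\ref{growth}). This proves the
claim.

Finally, by (\ref{growth}) there are infinitely many distinct curves
$\gamma_n(C)$, and hence infinitely many distinct curves $f_n(C)$. They are all
defined over one finite field, so their degrees are unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X\to\proj^1$ be a non-isotrivial genus one fibration. By the theorem of
Bogomolov and Mumford, which holds in any characteristic, an ample divisor on $X$
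is linearly equivalent to a sum of rational curves, \cite{mori-mukai},
\cite{bht}, \cite{li-liedtke}. One of these curves dominates the base. Let
$R\simeq\proj^1$ be its normalization.

The pullback of the generic fibre to $\F(R)$ has a rational point, given by
$R\to X$. It is therefore an elliptic curve with nonconstant $j$-invariant. Let
$Y\to R$ be its minimal regular model and $\varphi:Y\dashrightarrow X$ the
projection. Then $\varphi\circ O$ is the map $R\to X$, which is birational onto
its image. So Theorem \ref{general} applies, whether or not $R\to\proj^1$ is
separable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threefold}]
Let $f:C\to X$ be a singular model, and let $A\seq C$ be the reduced preimage of
the singular locus of $f(C)$. Choose a function $v:C\to\proj^1$ which is
injective on $A$ and unramified at every point of $A$. Then
$(f,v):C\to X\times\proj^1$ is injective and unramified, so it is a closed
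embedding.
\end{proof}

\begin{remark}
The same proof applies to any non-isotrivial genus one fibration over $\F$ with a
rational curve dominating the base. This includes all Enriques surfaces with a
non-isotrivial genus one fibration, since a suitable rational curve can be found
on the K3 cover. It also includes surfaces of Kodaira dimension one.
\end{remark}

\section{Lifting singular models}\label{lifting}

Recall that a K3 surface $X$ over $\F$ is \emph{ordinary} if Frobenius acts
bijectively on $H^2(X,\OO_X)$, or equivalently if $X$ is Frobenius split. We lift
singular models by the dimension count used for rational curves in \cite{bht} and
\cite{li-liedtke}. It requires the following bound.

\begin{lem}\label{dim-bound}
Let $X$ be an ordinary K3 surface, and let $f:C\to X$ be a singular model of a
smooth curve of genus $h$. Then the moduli stack of stable maps to $X$ has
dimension at most $h$ at $f$.
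\end{lem}

\begin{proof}
Stable maps near $f$ have smooth domain and are birational onto their images, so
they are determined by their images. Suppose the lemma fails. Then there is an
irreducible family $\mathcal{C}\to S$ of such maps whose images form a family of
dimension $h+1$. A positive-dimensional family of distinct integral curves sweeps
out $X$. Imposing one point at a time, we see that some member passes through
$h+1$ general points of $X$. So the relative symmetric product
$\mathcal{C}^{(h+1)}$ dominates $\mathrm{Sym}^{h+1}X$.

The general fibre of $\mathcal{C}^{(h+1)}\to\Pic^{h+1}(\mathcal{C}/S)$ is a
projective line. It is not contracted in $\mathrm{Sym}^{h+1}X$, as the maps in
the family are finite. Hence the Hilbert scheme $X^{[h+1]}$ is uniruled.

On the other hand, $X^{[h+1]}$ is smooth and projective with trivial canonical
bundle. In odd characteristic, the Hilbert schemes of points of a smooth
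Frobenius split surface are Frobenius split, \cite{kumar-thomsen}. A smooth,
projective, Frobenius split variety with trivial canonical bundle is not
uniruled, \cite{pz}. This is a contradiction.
\end{proof}

We also need canonical coordinates, \cite[\S 2]{deligne-illusie}. Write
$W=W(\F)$. The universal deformation space $\mathrm{Spf}\,R$ of an ordinary K3
surface $X$ is a formal torus of relative dimension $20$ over $W$. The
crystalline Chern class embeds $\Pic(X)\otimes\Z_p$ into its character group, and
the locus over which a line bundle extends is the kernel of the corresponding
character.

\begin{proof}[Proof of Theorem \ref{lift}]
Let $X$ be the Kummer surface of a product $E_1\times E_2$ of ordinary elliptic
curves. It is ordinary. Choose two $2$-torsion points on each factor. The four
fibres of the two projections over these points give four smooth rational curves
on $X$. Together with the four exceptional curves over their intersection points,
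they form a cycle of type $I_8$. This cycle is a fibre of a genus one fibration
on $X$. A fibration with a multiplicative fibre is not quasi-elliptic, and its
$j$-invariant has a pole. So Theorem \ref{main} gives a singular model
$f:C\to X$.

Let $A$ be the deformation ring of the triple $(X,C,f)$. It is a quotient of a
power series ring over $R$ in $3h-3+h^0(f^*T_X)$ variables by at most
$h^1(f^*T_X)$ equations. As $\chi(f^*T_X)=2-2h$,
$$\dim A\geq 21+(3h-3)+(2-2h)=h+20.$$
The line bundle $M=\OO_X(f(C))$ extends over $A$, as the determinant of the
direct image of the structure sheaf of the universal curve. Choose an ample line
bundle $H$ on $X$ which is not proportional to $M$. The locus over which $H$
extends is defined by one equation. Let $A'$ be the quotient of $A$ by this
equation, so that $\dim A'\geq h+19$.

The characters of $M$ and $H$ are linearly independent over $\Z_p$. So the locus
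in $\mathrm{Spec}\,R/pR$ over which both bundles extend has dimension $18$. The
scheme $\mathrm{Spec}\,A'/pA'$ maps to this locus, and its closed fibre has
dimension at most $h$ by Lemma \ref{dim-bound}. Thus
$$\dim A'/pA'\leq h+18<\dim A'.$$
So $p$ is not nilpotent in the complete local ring $A'$, and there is a local
homomorphism from $A'$ to a discrete valuation ring $\Lambda$ which is finite and
flat over $W$.

We obtain a formal lift of $(X,H,C,f)$ over $\Lambda$. As $H$ is ample,
Grothendieck's existence theorem makes it algebraic. The lifted morphism
$F:\mathcal{C}\to\mathcal{X}$ is finite. By Nakayama's lemma,
$\OO_{\mathcal{X}}\to F_*\OO_{\mathcal{C}}$ is surjective near the generic point
of $f(C)$. Hence the geometric generic fibre of $F$ is birational onto its image.
\end{proof}

\section{The obstruction over the complex numbers}

In this section we work over $\C$.

\begin{proof}[Proof of Proposition \ref{obstruction}]
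The conclusion is a constructible condition on $s$, so it suffices to prove it on
a nonempty open set in the Euclidean topology. Singular models on polarized K3
surfaces are parametrized by countably many varieties. After replacing $S$ by a
variety \'etale over it, we may therefore assume that there is a family of
polarized K3 surfaces $\mathcal{X}\to S$ and a morphism
$\mathcal{C}\to\mathcal{X}$ which is a singular model on every fibre.

On a small open subset of $S$, the map to the $19$-dimensional deformation space
of the polarized K3 surface has constant rank. Its fibres are submanifolds $S_0$
of dimension at least $\dim S-19$, over which $\mathcal{X}$ is a trivial family.
Write $\rho:\mathcal{C}_0\to S_0$ for the restricted family of curves and
$F:\mathcal{C}_0\to X$ for the map to the constant surface. Let $\omega$ be a
nonzero holomorphic two-form on $X$. In the exact sequence
$$0\to\rho^*\Omega^2_{S_0}\to\Omega^2_{\mathcal{C}_0}\to
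\rho^*\Omega^1_{S_0}\otimes K_{\mathcal{C}_0/S_0}\to 0,$$
the section $F^*\omega$ of the middle term maps to a section $\sigma$ of the last
term. For $s\in S_0$ and $U=T_sS_0$, this gives
$\sigma_s\in\Hom(U,H^0(K_{C_s}))$. On restricting the sequence to $C_s$, the
coboundary map is $\pm\Phi_U$. As $\sigma_s$ lifts to the middle term,
$\Phi_U(\sigma_s)=0$.

After shrinking the open set, $\sigma_s$ has constant rank. Suppose it is not
injective. Then there is a disc $\Delta\seq S_0$ whose tangent vectors lie in the
kernel of $\sigma$. This means that $F^*\omega$ vanishes on the surface
$\rho^{-1}(\Delta)$. So $F$ has rank at most one on this surface, and the curve
$F(C_s)$ does not depend on $s\in\Delta$. Its normalization $C_s$ is then
constant along $\Delta$, contradicting the injectivity of the Kodaira--Spencer
map.
\end{proof}

\begin{lem}\label{koszul}
Let $C$ be a Brill--Noether general curve of genus $h\geq 189$. A general
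subspace of $H^1(C,T_C)$ of dimension $24$ contains no five-dimensional subspace
$U$ such that the kernel of $\Phi_U$ contains an injective map.
\end{lem}

\begin{proof}
We parametrize subspaces by linear maps $\kappa:\C^{24}\to H^1(C,T_C)$. Fix a
five-dimensional subspace $U\seq\C^{24}$ and an injective map
$\sigma:U\to H^0(K_C)$. The equations
\begin{equation}\label{symmetric}
\kappa(v)\cup\sigma(w)=\kappa(w)\cup\sigma(v),\qquad v,w\in U,
\end{equation}
are linear in $\kappa$. By Serre duality, the codimension of their solution space
is the rank of
\begin{align*}
\mu:\textstyle\bigwedge^2U\otimes H^0(K_C)&\to U\otimes H^0(K_C^2),\\
(v\wedge w)\otimes\alpha&\mapsto v\otimes\sigma(w)\alpha-w\otimes\sigma(v)\alpha.
\end{align*}
Choose a basis $v_1,\dots,v_5$ of $U$ and let $U_i$ be the span of
$v_1,\dots,v_i$. The map $\mu$ sends $\bigwedge^2U_i\otimes H^0(K_C)$ into
$U_i\otimes H^0(K_C^2)$. Modulo $U_{i-1}\otimes H^0(K_C^2)$, the image is
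$v_i\otimes(\sigma(U_{i-1})\cdot H^0(K_C))$. Hence
$$\operatorname{rank}\mu\geq\sum_{i=1}^4\dim\big(\sigma(U_i)\cdot H^0(K_C)\big).$$

The first term is $h$. Let $A$ be the line bundle of the moving part of the
pencil $\sigma(U_2)$. We have $h^0(A)\geq 2$, and $h^0(A)h^1(A)\leq h$ by
Brill--Noether generality. The base point free pencil trick gives
$$\dim\big(\sigma(U_2)\cdot H^0(K_C)\big)=2h-h^1(A)\geq\frac{3h}{2}.$$
The last two terms are at least as large, so
$\operatorname{rank}\mu\geq 11h/2$.

The pairs $(U,\sigma)$, with $\sigma$ taken up to a scalar, depend on
$95+5h-1$ parameters. For $h\geq 189$ we have $5h+94<11h/2$. So a general
$\kappa$ satisfies (\ref{symmetric}) for no such pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trdeg}]
Let $M\seq\mathcal{M}_h$ be the smooth variety of curves without nontrivial
automorphisms, and let $\mathbb{G}\to M$ be the Grassmann bundle of
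$24$-dimensional subspaces of its tangent spaces. Consider the set of those
subspaces which contain a five-dimensional $U$ with an injective map in the
kernel of $\Phi_U$. This set is constructible and defined over $\overline{\Q}$.
By Lemma \ref{koszul}, its closure $Z$ is a proper subset of $\mathbb{G}$.

Choose a $\overline{\Q}$-point of $\mathbb{G}\setminus Z$. Let $S\seq M$ be a
smooth, irreducible, locally closed subvariety of dimension $24$, defined over
$\overline{\Q}$, which has this point as one of its tangent spaces. After
shrinking $S$, none of its tangent spaces lies in $Z$.

Let $C$ be the curve corresponding to a point of $S(\C)$ which is generic over
$\overline{\Q}$. It is defined over a field isomorphic to $\overline{\Q}(S)$,
which has transcendence degree $24$. Suppose that $C$ has a singular model on a
K3 surface. All points of $S(\C)$ which are generic over $\overline{\Q}$ are
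conjugate under $\mathrm{Aut}(\C/\overline{\Q})$, so the very general curve in
$S$ has such a model too. By Proposition \ref{obstruction}, the general tangent
space of $S$ then lies in $Z$. This is a contradiction.
\end{proof}

\end{document}
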